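\documentclass{amsart}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\tLam}{\widetilde{\Lambda}}
\newcommand{\tF}{\widetilde{\mathcal{F}}}
\newcommand{\short}{\widehat}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{question}{Question}

\title{Isoperimetric inequalities for lattices in connected Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Dehn function of a lattice in a connected Lie group, and hence that of any arithmetic group, is either polynomially bounded or exponential, and we determine which case occurs. When the nonuniform semisimple factors of the lattice have rank at least $3$, the lattice satisfies the same polynomial isoperimetric inequalities as the Lie group. The proof uses randomly translated discs in the Lie group as templates for discs in the lattice. Averaging over the radical then produces shortcuts whose relations can all be filled efficiently.
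\end{abstract}
\maketitle

\section{Introduction}

The Dehn function $\delta_J$ of a group $J$ records how many relators are needed to contract a loop of a given length. It is defined for finitely presented groups and for connected Lie groups, and its growth rate is invariant under quasi-isometry. A cocompact lattice therefore has the same Dehn function as the Lie group containing it. A nonuniform lattice may not, since an efficient disc in the Lie group can run far into the cusps.

Two classes of lattices are well understood. The first is the class of cocompact lattices. Cornulier and Tessera \cite{CT} proved that the Dehn function of a connected Lie group is polynomially bounded or exponential, and they gave a criterion, in terms of weights and Lie algebra homology, which decides between the two.

The second is the class of irreducible nonuniform lattices in semisimple groups, where the answer depends on the real rank. In rank $1$, the lattice is hyperbolic relative to virtually nilpotent subgroups and its Dehn function is polynomially bounded \cite{Gromov,Farb}. In rank $2$, Leuzinger and Pittet \cite{LP} showed that it is exponential. In higher rank, Young proved a quartic bound \cite{YoungQuartic} and then a quadratic bound \cite{YoungQuad} for $\SL(p,\Z)$, $p\ge5$. Leuzinger and Young \cite{LY} then proved a quadratic bound for all such lattices of rank at least $3$.

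A general lattice has both cusps and a radical. Examples include $\Z^p\rtimes\SL(p,\Z)$, the block triangular subgroups of $\SL(p,\Z)$, and many other groups of integer points of non-reductive algebraic groups. The results above do not cover these groups. The radical is typically exponentially distorted, so general estimates for extensions or for actions with infinite stabilizers, such as \cite{LW}, give no polynomial bound. Gromov \cite{Gromov} indicated an exponential upper bound for lattices, but to our knowledge the following question has remained open.

\begin{question}
Which lattices in connected Lie groups satisfy a polynomial isoperimetric inequality? Is the Dehn function exponential for all the others?
\end{question}

Let $\Gamma$ be a lattice in a connected Lie group $\cG$. Let $\overline{\cG}$ be the largest quotient of $\cG$ which is semisimple, center-free, and without compact factors. The image of $\Gamma$ in $\overline{\cG}$ is a lattice, so it is commensurable with a product of irreducible lattices in factors of $\overline{\cG}$. We call those which are not cocompact the \emph{nonuniform factors} of $\Gamma$. The \emph{rank} of such a factor is the real rank of the group in which it is a lattice. We will prove:

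\begin{thm}\label{thm:main}
Let $\Gamma$ be a lattice in a connected Lie group $\cG$. If $\delta_\cG$ is exponential, or if $\Gamma$ has a nonuniform factor of rank $2$, then $\delta_\Gamma(\ell)\sim e^\ell$. In every other case, $\delta_\Gamma$ is polynomially bounded.
\end{thm}

If $\mathbf G$ is any linear algebraic group over $\Q$, then a finite-index subgroup of $\mathbf G(\Z)$ is a lattice in a connected Lie group \cite{BHC}. The theorem thus applies to every arithmetic group. When there are no factors of small rank, we can also compare exponents.

\begin{thm}\label{thm:sharp}
Suppose that every nonuniform factor of $\Gamma$ has rank at least $3$, and let $\alpha\ge2$. Then $\delta_\Gamma(\ell)\lesssim\ell^\alpha$ if and only if $\delta_\cG(\ell)\lesssim\ell^\alpha$.
\end{thm}

\begin{cor}\label{cor:examples}
For $p\ge4$, the Dehn function of $\Z^p\rtimes\SL(p,\Z)$ is quadratic. The same holds for the group of block upper triangular matrices in $\SL(p,\Z)$ whenever all the diagonal blocks have size at least $4$.
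\end{cor}

We do not determine the exponent when there are nonuniform factors of rank $1$.

Section~\ref{sec:prelims} collects the results we use, and Section~\ref{sec:overview} outlines the argument. Theorem~\ref{thm:main} is proved in Sections~\ref{sec:words}--\ref{sec:filling}. Theorem~\ref{thm:sharp} and the corollary are proved in Section~\ref{sec:sharp}.

The method starts from the main idea of \cite{YoungQuartic}: a disc in the ambient space, cut into cells of unit size, serves as a template for a disc in the lattice, and large elements are replaced by shortcuts. Choosing the template at random, and using a polynomial bound to improve itself, are ideas of Leuzinger and Young \cite{LY}. Lemma~\ref{lem:generate} adapts their construction of a path in a random flat. The averaging in Section~\ref{sec:average} is modeled on the self-correction of approximate homomorphisms due to Blum, Luby, and Rubinfeld \cite{BLR}. The main theorems of \cite{CT,LP,LY} are used as inputs and are not reproved.

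\section{Preliminaries}\label{sec:prelims}

We first fix our conventions for Dehn functions, then recall the known cases, and finally replace $\cG$ and $\Gamma$ by more convenient groups.

Let $J$ be a locally compact group with a compact generating set $\Sigma$. More generally, $\Sigma$ may be a compact set with a continuous map to $J$. A \emph{word} is a formal product of elements of $\Sigma$ and their formal inverses, and it is \emph{null} if it represents $1$. We write $\ell(w)$ for the length of a word and $|x|_J$ for the word length of $x\in J$. The group is \emph{compactly presented} if the null words of some bounded length form a set of defining relators. The \emph{area} $\delta_J(w)$ of a null word is then the least number of conjugates of relators whose product is freely equal to $w$. We call $\delta_J(v,w)=\delta_J(vw^{-1})$ the \emph{cost} of converting $v$ to $w$. The Dehn function $\delta_J(\ell)$ is the largest area of a null word of length at most $\ell$.

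We write $f\lesssim g$ if $f(\ell)\le cg(c\ell+c)+c\ell+c$ for some $c$, and $f\sim g$ if $f\lesssim g\lesssim f$. Up to $\sim$, the Dehn function is a quasi-isometry invariant, and it does not increase on passing to a quasi-retract; see \cite{Alonso} and \cite[\S2]{CT}. A continuous homomorphism increases lengths and areas by at most a constant factor, up to an error linear in the length. The letters $c$ and $C$ denote positive constants which may change from line to line.

\begin{thm}[\cite{CT}]\label{thm:CT}
The Dehn function of a connected Lie group is either polynomially bounded or equivalent to $e^\ell$. It is at most quadratic for a group $N\rtimes\R^k$, where $N$ is simply connected and nilpotent, $\R^k$ acts diagonalizably on the Lie algebra of $N$, and no segment joining two weights contains $0$.
\end{thm}

Let $L$ be a connected center-free semisimple group without compact factors, with a left-invariant Riemannian metric, and let $X$ be its symmetric space. For $x\in L$, let $|x|_L$ be the distance from $1$ to $x$. Given a lattice $\Lambda\subset L$, let $\vol$ be the invariant probability measure on $\Lambda\backslash L$. The \emph{depth} $d(x)$ is the distance from $x$ to $\Lambda$.

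\begin{thm}\label{thm:known}
Suppose that $\Lambda$ is irreducible and nonuniform.
\begin{enumerate}
\item\label{k:dehn} The function $\delta_\Lambda$ is polynomially bounded in rank $1$, exponential in rank $2$, and quadratic in rank at least $3$ \cite{Gromov,Farb,LP,LY}.
\item\label{k:LMR} In rank at least $2$, $\Lambda$ is quasi-isometrically embedded in $L$ \cite{LMR}.
\item\label{k:tail} We have $\vol\{x\mid d(x)>t\}\le Ce^{-ct}$ \cite{KM}.
\item\label{k:retract} There is a retraction of $X$ onto a $\Lambda$-invariant cocompact subset $X_0$ which, on the $t$-neighborhood of $X_0$, is locally $e^{C(t+1)}$-Lipschitz and moves points by at most $C(t+1)$.
\end{enumerate}
\end{thm}

For (\ref{k:retract}), see \cite{Leuzinger} and \cite[\S1.1]{LY}. In rank $1$, the retraction pushes each horoball onto its boundary. Parts (\ref{k:LMR})--(\ref{k:retract}) pass to products.

Now let $\Gamma$ be a lattice in a connected Lie group $\cG$. The image of $\Gamma$ in $\overline{\cG}$ is a lattice, and $\Gamma$ meets the kernel of $\cG\to\overline{\cG}$ in a cocompact subgroup; see \cite[Ch.~VIII]{Rag}, \cite{Geng}, and \cite{Mostow}. After passing to a finite-index subgroup, we may assume that this image is a product of irreducible lattices. Let
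$$\Lambda=\prod_i\Lambda_i\subset L=\prod_i L_i$$
be the product of the nonuniform ones. If there are none, then $\Gamma$ is cocompact and our theorems follow from Theorem~\ref{thm:CT}. We therefore assume that $L\ne1$.

Let $\cG=\Rad\cdot S$ be a Levi decomposition, and let $Z(S)$ be the center of $S$. Consider the quotient map
$$q:\cG\to\cG/(\Rad\cdot Z(S))=L\times L'.$$
Let $B\subset L$ and $B'\subset L'$ be the solvable parts of Iwasawa decompositions, and put
$$G=q^{-1}(L\times B'),\qquad H=q^{-1}(\Lambda\times B'),\qquad R=q^{-1}(1\times B').$$
Then $G$ is cocompact in $\cG$, and both $H$ and $\Gamma$ are cocompact in $q^{-1}(\Lambda\times L')$. Hence
$$\delta_G\sim\delta_\cG,\qquad\delta_H\sim\delta_\Gamma,$$
and we will work with $G$ and $H$ from now on. Let $\pi:G\to L$ be the projection, so that $R=\ker\pi$ and $H=\pi^{-1}(\Lambda)$. For $x\in G$, put $d(x)=d(\pi(x))$.

The identity component $R^0$ is solvable, and $R=R^0Z(S)$. Let $U$ be the nilradical of $R^0$. It is a closed connected nilpotent normal subgroup of $G$, and it contains $[R^0,R^0]$ and $[\cG,\Rad]$. It follows that $R/U$ is central in $G/U$.

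Let $\tL$ be the universal cover of $L$, let $Z$ be the kernel of $\tL\to L$, and let $\tLam$ be the preimage of $\Lambda$. The Levi decomposition gives a homomorphism $\tL\to G$ lifting the covering map. We use it to regard elements of $\tL$ as elements of $G$, so that $G=R\tL$ and $H=R\tLam$.

The extension $\tL\to L$ is defined by a bounded cocycle \cite{CMPS}. That is, there is a Borel section $\tau:L\to\tL$, bounded on compact sets, such that
\begin{equation}\label{eq:cocycle}
\{\tau(x)\tau(y)\tau(xy)^{-1}\mid x,y\in L\}\text{ is a finite subset of }Z.
\end{equation}
Consequently, $(x,z)\mapsto\tau(x)z$ is a quasi-isometry $L\times Z\to\tL$. For any lattice $\Delta\subset L$ with preimage $\widetilde\Delta$, it is also a quasi-isometry $\Delta\times Z\to\widetilde\Delta$. In particular, $Z$ is undistorted in $\tL$, and
\begin{equation}\label{eq:central}
\delta_{\tL}(\ell)\lesssim\ell^2,\qquad \delta_{\widetilde\Delta}(\ell)\lesssim\delta_\Delta(\ell)+\ell^2 .
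\end{equation}

Fix compact generating sets $\Sigma_R$ for $R$ and $\Sigma_L$ for $\tL$ which are neighborhoods of the identity, and a finite generating set $\Sigma_\Lambda\subset\Sigma_L$ for $\tLam$. We assume that all three contain a fixed finite generating set of $Z$. We generate $G$ by $\Sigma_G=\Sigma_R\sqcup\Sigma_L$ and $H$ by $\Sigma_H=\Sigma_R\sqcup\Sigma_\Lambda$.

Finally, we need a quantitative form of the amenability of $R$, with lengths measured in $G$. For probability measures, let $\|\mu-\mu'\|=\sup_E|\mu(E)-\mu'(E)|$. Throughout the paper, $\epsilon=1/100$.

\begin{lemma}\label{lem:folner}
For each integer $n\ge1$, there is a probability measure $\mu_n$ on $R$, supported on elements $v$ with $|v|_G\le Cn$, such that $\|u\mu_n-\mu_n\|\le\epsilon$ for all $u\in R$ with $|u|_G\le n$.
\end{lemma}

\begin{proof}
Tessera \cite{Tessera} proved that a connected amenable Lie group has linear isoperimetric profile inside balls. Thus, for every $r\ge1$, it carries a probability measure $\nu_r$, supported in the ball of radius $Cr$, with $\|u\nu_r-\nu_r\|\le C|u|/r$ for all $u$. This property passes to products with $\Z^k$. It also passes from a finite-index subgroup to the whole group, by averaging the translates of $\nu_r$ by coset representatives.

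Let $Q=\pi^{-1}(B)$. This is a cocompact subgroup of $G$ containing $R$. Its identity component $Q^0$ is solvable, and $Q=Q^0Z(S)$. Since $\Ad(S)$ has finite center, a finite-index subgroup of $Z(S)$ is central in $\cG$. Hence $Q$ has a finite-index subgroup $Q^0\times\Z^k$, and so $Q$ carries measures $\nu_r$ as above.

Choose a shortest element $t(Rx)$ in each coset $Rx\subset Q$, in a Borel way. The map $x\mapsto x\,t(Rx)^{-1}$ from $Q$ to $R$ commutes with left multiplication by $R$ and at most doubles lengths. Let $\mu_n$ be the image of $\nu_r$, where $r$ is a large multiple of $n$.
\end{proof}

\section{Overview of proof}\label{sec:overview}

A fundamental domain for $\Lambda$ gives an $H$-equivariant map $\rho:G\to H$. As in \cite{YoungQuartic}, we can use $\rho$ to turn a disc in $G$ into a disc in $H$. We apply $\rho$ to the vertices, join the images of adjacent vertices by words, and fill the loop coming from each $2$-cell. For $\SL(p,\Z)$, these loops can be filled by calculations with elementary matrices. In our generality there is no such calculation, and we begin with only a crude bound: a cell at depth $t$ costs $e^{O(t)}$.

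The crude bound suffices if the disc has polynomial area and logarithmic depth. Since the cusps have exponentially small volume, most translates of a disc of polynomial area do have logarithmic depth. The difficulty is that translating a disc also moves its boundary. We can fill most loops in this way, but we need to fill a prescribed one.

Amenability of $R$ overcomes this. To represent a prescribed $u\in R$, we choose a random point $x$ near $1$ and a random point $z$ in a large, almost invariant subset of $xR$. We then travel from $x$ to $z$ and from $z$ to $ux$. The first leg is a random translate of a path in $G$. So is the second, up to a small error in distribution, because $u^{-1}z$ is distributed almost like $z$. Templates show that most of the resulting words can be converted into one another cheaply, and we take a typical one as the shortcut $\short u$. The same reasoning fills the relations
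$$\short u\,\short{u'}=\short{uu'},\qquad \short u\,s=s\,\short{s^{-1}us}\quad(s\in\Sigma_\Lambda)$$
for \emph{all} $u$ and $u'$. These relations reduce the filling problem in $H$ to the filling problem in $\Lambda$.

For the lower bound, we find hard loops in $G$ of a special form and move them into $H$. For Theorem~\ref{thm:sharp}, we repeat the construction of shortcuts, now knowing that a cell at depth $t$ costs only a power of $t$. The remaining task is to move a shortcut past a long word in $\Sigma_\Lambda$ in boundedly many steps, and for this we use exponential mixing.

\section{Constructing words and crude fillings}\label{sec:words}

In this section, we construct the words that will replace the edges of a template, and we bound the cost of its cells. We start with explicit short words for elements of $R$. As in \cite{LMR,YoungQuartic}, they come from conjugating by powers of semisimple elements. Recall that an element of $L$ is \emph{$\R$-regular} if its hyperbolic part is conjugate into the interior of a Weyl chamber.

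\begin{lemma}\label{lem:explicit}
There are $C>0$ and $a_1,\dots,a_k\in\tLam$, with $\R$-regular images in $L$, such that the following holds. If $n\ge1$ and $m\ge Cn$, then every $u\in R$ with $|u|_G\le n$ can be written as
$$u=(a_1^mx_1a_1^{-m})\cdots(a_k^mx_ka_k^{-m})\,r,$$
where $x_j\in\Sigma_R$ and $r$ is a word in $\Sigma_R$ of length at most $Cn$. In particular, $|u|_H=O(|u|_G)$.
\end{lemma}

\begin{proof}
Let $\mathfrak g$ be the Lie algebra of $\cG$, and let $\mathfrak l\subset\mathfrak g$ be that of $\tL$. Put $\mathfrak w=[\mathfrak l,\mathfrak{rad}]$, and let $\mathfrak v$ be the subalgebra generated by $\mathfrak w$. It lies in the nilradical of $\mathfrak g$. Since $\mathfrak g$ is the sum of $\mathfrak l$, the centralizer of $\mathfrak l$, and $\mathfrak w$, the subalgebra $\mathfrak v$ is an ideal.

Write $u$ as a product of $O(n)$ letters, each of which is a small element of $\tL$, a small element of $R^0$, or one of finitely many elements of $Z(S)$. The commutator of a letter from $\tL$ with a letter of either other type is the exponential of a bounded element of $\mathfrak v$. Move the letters from $\tL$ to the right by $O(n^2)$ transpositions. Each time a commutator appears, move it to the far left by conjugation. This gives
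$$u=\exp(Y_1)\cdots\exp(Y_M)\,r_0\,z,$$
where $M=O(n^2)$, $Y_i\in\mathfrak v$, $\|Y_i\|\le e^{Cn}$, $|r_0|_R=O(n)$, and $|z|_{\tL}=O(n)$. Since $\pi(u)=1$, we have $z\in Z$. Since $Z$ is undistorted in $\tL$, the element $r=r_0z$ has length $O(n)$ in $R$. By the Baker--Campbell--Hausdorff formula, $u=\exp(Y)r$ with $Y\in\mathfrak v$ and $\|Y\|\le e^{Cn}$.

By \cite{PR}, there is an $a\in\tLam$ with $\R$-regular image. Let $E\subset\mathfrak w$ be the sum of the generalized eigenspaces of $\Ad(a)$ whose eigenvalues have modulus greater than $1$. Every irreducible summand of the $\mathfrak l$-module $\mathfrak w$ is nontrivial, so it meets $E$ nontrivially. By the Borel density theorem, the $\tLam$-translates of $E$ span $\mathfrak w$. Thus $\mathfrak w$ has a basis $W_j$ such that $\|\Ad(a_j)^{-m}W_j\|\le Ce^{-cm}$ for suitable conjugates $a_j\in\tLam$ of $a$.

The $W_j$ generate the nilpotent algebra $\mathfrak v$. Working down its lower central series with iterated commutators, we can write $\exp(Y)$ as a product of boundedly many elements $\exp(tW_j)$ with $|t|\le e^{Cn}$. We list the $a_j$ with repetitions to match this product. Finally,
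$$\exp(tW_j)=a_j^m\exp\bigl(t\Ad(a_j)^{-m}W_j\bigr)a_j^{-m},$$
and the middle factor lies in $\Sigma_R$ once $m/n$ is large enough.
\end{proof}

\begin{lemma}\label{lem:edges}
Each $h\in H$ is represented by a word $\omega(h)$ in $\Sigma_H$ with the following properties, where $t=|h|_G+1$. Its length is at most $e^{Ct}$, and each of its prefixes has length at most $Ct$ as an element of $G$. If no $\Lambda_i$ has rank $1$, then its length is at most $Ct$.
\end{lemma}

\begin{proof}
Retracting a geodesic by Theorem~\ref{thm:known}(\ref{k:retract}) gives a path from $1$ to $\pi(h)$ in the Cayley graph of $\Lambda$. It has length at most $e^{Ct}$ and stays in the ball of radius $Ct$ in $L$. If no factor has rank $1$, we use a path of length $O(t)$ instead, which exists by Theorem~\ref{thm:known}(\ref{k:LMR}). By \eqref{eq:cocycle}, applying $\tau$ to the path gives a word for $\tau(\pi(h))$ with the required properties. The element $u=\tau(\pi(h))^{-1}h$ lies in $R$ and has $|u|_G=O(t)$. We append the word for $u$ given by Lemma~\ref{lem:explicit}.
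\end{proof}

\begin{lemma}\label{lem:crude}
Let $w$ be a null word in $\Sigma_H$ of length $\ell\ge1$. Suppose that each prefix of $w$ has length at most $t$ as an element of $G$, where $t\ge1$. Then $\delta_H(w)\le(\ell e^t)^C$. In particular, $\delta_H(\ell)\lesssim e^\ell$.
\end{lemma}

\begin{proof}
In this proof, call a quantity \emph{moderate} if it is at most $(\ell e^t)^C$.

The group $R/U$ is compactly generated and abelian, so it is quasi-isometric to a Euclidean space $E$. Since it is central in $G/U$, the map $(b,x)\mapsto b\tau(x)$ gives quasi-isometries
$$R/U\times L\to G/U,\qquad R/U\times\Lambda\to H/U.$$
The image of $w$ thus corresponds to a loop in $E\times X_0$. It has length $O(\ell)$ and lies in a ball of radius $O(t)$ in $E\times X$. Cone it off by geodesics in $E\times X$, and retract the cone to $E\times X_0$. This gives a van Kampen diagram for $w$ over $H/U$ of moderate size, whose vertices have length $O(t)$ in $G/U$.

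It follows that $w$ is freely equal to a product of moderately many words $w_ir_iw_i^{-1}$. Here $r_i$ is a relator of $H/U$, and $w_i$ labels a path of moderate length in the diagram. In $H$, the word $r_i$ represents $\exp(Y_i)$ for some bounded $Y_i$ in the Lie algebra $\mathfrak u$ of $U$.

We claim that each subword of $w_i$ acts on $\mathfrak u$ with moderate norm. The letters act by bounded matrices which are block triangular with respect to the lower central series. The diagonal blocks factor through $G/U$, so for any subword they have norm at most $e^{Ct}$. Expand a product of these matrices into diagonal and off-diagonal parts. A nonzero term has at most $\dim\mathfrak u$ off-diagonal factors, so there are moderately many terms, each of moderate norm. This proves the claim.

Connected nilpotent Lie groups have polynomially bounded Dehn functions \cite{Gromov}. For a moderate integer $M$, we can therefore convert $r_i$ to $\exp(Y_i/M)^M$ at moderate cost. By the claim, we can choose $M$ so that the conjugate of $\exp(Y_i/M)$ by each suffix of $w_i$ lies in $\Sigma_R\cap U$. Conjugating by one letter at a time converts $w_ir_iw_i^{-1}$ to a word of length $M$ in $\Sigma_R\cap U$, again at moderate cost. The product of these words is a null word in $U$ of moderate length, so it has moderate area.
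\end{proof}

\section{Using discs as templates}\label{sec:templates}

In this section, we transfer words and discs from $G$ to $H$, and we estimate the result for a random base point.

Choose Borel fundamental domains $\cF_i$ for $\Lambda_i\backslash L_i$ consisting of shortest coset representatives, and let $\cF=\prod\cF_i$. Then $\tF=\tau(\cF)$ is a fundamental domain for $\tLam\backslash\tL$. We identify $\cF$ and $\tF$ with the probability space $H\backslash G=\Lambda\backslash L$. Every $x\in G$ is uniquely of the form $\rho(x)f$ with $\rho(x)\in H$ and $f\in\tF$. The map $\rho$ satisfies
$$\rho(hx)=h\rho(x)\quad(h\in H),\qquad |\rho(x)^{-1}x|_G=O(1+d(x)).$$

For $x\in G$ and a letter $y\in\Sigma_G$, define
$$T(x,y)=\omega\bigl(\rho(x)^{-1}\rho(xy)\bigr),\qquad T(x,y^{-1})=T(xy^{-1},y)^{-1}.$$
Extend this to words by $T(x,ww')=T(x,w)T(xw,w')$. Then $T(x,w)$ is a word in $\Sigma_H$ representing $\rho(x)^{-1}\rho(xw)$. It depends on $x$ only through the coset $Hx$, and freely equal words have freely equal images. We choose $\omega$ to be Borel, which is possible because each $\omega(h)$ is chosen from a compact set of words. All events considered below are then measurable.

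We say that a pair of exponents $\alpha,\beta\ge1$ is \emph{admissible} if for every $\eta>0$ there is a $C$ with the following property. For each $n\ge1$ and each word $w$ in $\Sigma_G$ of length at most $n$, there is a subset of $H\backslash G$ of measure at least $1-\eta$ on which
$$\ell(T(x,w))\le Cn^\beta\qquad\text{and, if $w$ is null,}\qquad\delta_H(T(x,w))\le Cn^\alpha.$$

\begin{lemma}\label{lem:template}
\
\begin{enumerate}
\item If $\delta_G$ is polynomially bounded, then some pair $(\alpha,\beta)$ is admissible.
\item Suppose that $\delta_G(\ell)\lesssim\ell^\alpha$, that $\delta_H$ is polynomially bounded, and that no $\Lambda_i$ has rank $1$. Then $(\alpha,1)$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y$ be a letter and let $r$ be a relator of $G$. By Lemmas~\ref{lem:edges} and~\ref{lem:crude}, both $\ell(T(x,y))$ and $\delta_H(T(x,r))$ are at most $\phi(d(x))$, where $\phi(t)=e^{C(t+1)}$. Under the hypotheses of (2), we may take $\phi(t)=C(t+1)^C$ instead.

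Let $p_i$ be the prefixes of $w$. If $w$ is null, write it freely as a product of at most $\delta_G(n)$ conjugates $q_jr_jq_j^{-1}$ of relators. Then $T(x,w)$ is freely a product of conjugates of the words $T(xq_j,r_j)$. Hence
$$\ell(T(x,w))\le\sum_i\phi(d(xp_i)),\qquad\delta_H(T(x,w))\le\sum_j\phi(d(xq_j)).$$
Right multiplication preserves $\vol$. By Theorem~\ref{thm:known}(\ref{k:tail}), each depth in these sums therefore exceeds $t$ with probability at most $Ce^{-ct}$.

For (1), let $M=n+1+\delta_G(n)$. With probability at least $1-\eta$, all the depths are at most $c^{-1}\log(CM/\eta)$. Both sums are then bounded by a fixed power of $CM/\eta$. For (2), each summand has bounded expectation, and we apply Markov's inequality.
\end{proof}

\section{Constructing shortcuts by averaging}\label{sec:average}

Throughout this section, $(\alpha,\beta)$ is an admissible pair. We will construct a shortcut for every element of $R$ and fill the relations among these shortcuts.

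For $x\in G$, let $\gamma(x)$ be a shortest word in $\Sigma_G$ representing $x$, chosen in a Borel way. Put
$$\langle x,y\rangle=T(x,\gamma(x^{-1}y)).$$
This word represents $\rho(x)^{-1}\rho(y)$, and $\langle hx,hy\rangle=\langle x,y\rangle$ for all $h\in H$. For $x\in G$ and $u,v\in R$, let
$$\sigma(x,v;u)=\langle x,xv\rangle\langle ux,xv\rangle^{-1}.$$
This represents $\rho(x)^{-1}u\rho(x)$, which is $u$ when $x\in\tF$. The definition gives two identities:
\begin{align}
\sigma(hx,v;u)&=\sigma(x,v;h^{-1}uh)\qquad(h\in H),\label{eq:equiv}\\
\sigma(x,v;uu')&=\sigma(x,v;u)\,\sigma(x,(x^{-1}u^{-1}x)v;u').\label{eq:mult}
\end{align}
The second holds up to free reduction.

We compare these words at different base points by means of quadrilaterals. Let $x,x'\in G$ and $n,n'\ge1$. Choose $v$ and $v'$ independently according to $\mu_n$ and $\mu_{n'}$, and put $z=xv$ and $z'=x'v'$. Let $p_C(x,x')$ be the probability that the null word
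\begin{equation}\label{eq:quad}
\langle x,x'\rangle\langle x',z'\rangle\langle z,z'\rangle^{-1}\langle x,z\rangle^{-1}
\end{equation}
has area greater than $C(n+n')^\alpha$. We suppress $n$ and $n'$ from the notation. The first lemma says that $p_C$ is usually small.

\begin{lemma}\label{lem:usually}
Let $\eta>0$ and $K\ge1$, and let $\Omega_1\subset\tF$ and $\Omega_2\subset\tL$ be bounded Borel sets. There is a $C$, independent of $n$ and $n'$, such that:
\begin{enumerate}
\item $\int_{\tF}p_C(x,xh)\,dx\le\eta$ for every $h\in G$ with $|h|_G\le K(n+n')$;
\item $\int_{\Omega_1}\int_{\Omega_2}p_C(x,x')\,dx'\,dx\le\eta$, where $dx'$ is Haar measure on $\tL$.
\end{enumerate}
\end{lemma}

\begin{proof}
When $x'=xh$, the word \eqref{eq:quad} is $T(x,w)$, where
$$w=\gamma(h)\gamma(v')\gamma(v^{-1}hv')^{-1}\gamma(v)^{-1}.$$
This is a null word of length $O(n+n')$ which does not depend on $x$. Admissibility and Fubini's theorem give (1). For (2), substitute $x'=xh$. Then $h$ ranges over a bounded subset of $\tL$, and we integrate (1) over this set, with a smaller $\eta$.
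\end{proof}

The number $p_C(x,x')$ does not involve $u$, but it controls the words $\sigma$ for all $u$ at once.

\begin{lemma}\label{lem:compare}
Let $u\in R$ satisfy $|x^{-1}ux|_G\le n$ and $|x'^{-1}ux'|_G\le n'$. Then
$$\delta_H\bigl(\sigma(x,v;u)\langle x,x'\rangle,\ \langle x,x'\rangle\sigma(x',v';u)\bigr)\le2C(n+n')^\alpha$$
except with probability at most $2p_C(x,x')+2\epsilon$.
\end{lemma}

\begin{proof}
Except with probability $p_C(x,x')$, we can convert $\langle z,z'\rangle$ to
$$\langle x,z\rangle^{-1}\langle x,x'\rangle\langle x',z'\rangle$$
at cost $C(n+n')^\alpha$. Now $u^{-1}z=x(x^{-1}u^{-1}x)v$, and similarly for $z'$. By Lemma~\ref{lem:folner}, the distribution of $(u^{-1}z,u^{-1}z')$ is within $2\epsilon$ of that of $(z,z')$. Apply the first sentence to this pair and translate by $u\in H$. Except with probability $p_C(x,x')+2\epsilon$, we can then also convert $\langle z,z'\rangle$ to
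$$\langle ux,z\rangle^{-1}\langle x,x'\rangle\langle ux',z'\rangle$$
at the same cost. Multiplying both displayed words by $\langle x,z\rangle$ on the left and by $\langle ux',z'\rangle^{-1}$ on the right gives the lemma.
\end{proof}

Fix a bounded set $\Omega\subset\tF$ of positive measure, and let
$$n(u)=|u|_G+2\max_{x\in\Omega}|x|_G+1.$$
Let $\sigma_n(u)$ be the random word $\sigma(x,v;u)$, where $x$ is uniform in $\Omega$ and $v$ is chosen independently according to $\mu_n$. This word represents $u$.

\begin{lemma}\label{lem:shortcuts}
For each $u\in R$, there is a word $\short u$ in $\Sigma_H$ of length $O(n(u)^\beta)$ which represents $u$. These words can be chosen so that the following hold, with constants independent of $u$, $u'$, and $n\ge1$.
\begin{enumerate}
\item\label{s:typical} If $n\ge n(u)$, then $\delta_H(\short u,\sigma_n(u))=O(n^\alpha)$ except with probability at most $9\epsilon$.
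\item\label{s:mult} If $|u|_G,|u'|_G\le n$, then $\delta_H(\short u\,\short{u'},\short{uu'})=O(n^\alpha)$.
\item\label{s:conj} If $|u|_G\le n$ and $s\in\Sigma_\Lambda^{\pm1}$, then $\delta_H(\short u\,s,\,s\,\short{s^{-1}us})=O(n^\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:usually}(2), we can fix $C$ so that the average of $p_C(x,sx')$ over $x,x'\in\Omega$ is at most $\epsilon$ for every $s\in\Sigma_\Lambda^{\pm1}\cup\{1\}$. The word $\langle x,sx'\rangle$ has bounded length and represents $s$, so it can be converted to $s$ at bounded cost. Suppose that $n\ge n(u)$ and $n'\ge n(s^{-1}us)$. By Lemma~\ref{lem:compare} and \eqref{eq:equiv}, independent samples satisfy
\begin{equation}\label{eq:samples}
\delta_H\bigl(\sigma_n(u)\,s,\ s\,\sigma_{n'}(s^{-1}us)\bigr)=O((n+n')^\alpha)
\end{equation}
except with probability at most $4\epsilon$.

By admissibility, the word $\langle x,xv\rangle$ has length $O(n^\beta)$ except with probability $\epsilon$. The distribution of $\langle ux,xv\rangle=\langle x,u^{-1}xv\rangle$ is within $\epsilon$ of that of $\langle x,xv\rangle$. Thus $\sigma_n(u)$ has length $O(n^\beta)$ except with probability $3\epsilon$.

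Take $s=1$ and $n=n'=n(u)$ in \eqref{eq:samples}, and condition on the first sample satisfying this length bound. The probability of failure is then at most $4\epsilon/(1-3\epsilon)<5\epsilon$. Hence some value $\short u$ of the first sample has length $O(n(u)^\beta)$ and can be converted to $\sigma_{n(u)}(u)$ at cost $O(n(u)^\alpha)$, except with probability $5\epsilon$. Applying \eqref{eq:samples} again with $s=1$ and $n'=n(u)$ proves (\ref{s:typical}).

For (\ref{s:mult}), use \eqref{eq:mult} with $v$ chosen according to $\mu_{n_1}$, where $n_1$ is the largest of $n(u)$, $n(u')$, and $n(uu')$. The three words in \eqref{eq:mult} are distributed as $\sigma_{n_1}(uu')$, as $\sigma_{n_1}(u)$, and within $\epsilon$ of $\sigma_{n_1}(u')$. With probability at least $1-28\epsilon>0$, all three can be converted to the corresponding shortcuts at cost $O(n^\alpha)$. The conclusion of (\ref{s:mult}) involves no random choices, so it holds.

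In the same way, (\ref{s:conj}) follows from (\ref{s:typical}) and \eqref{eq:samples}, since $22\epsilon<1$.
\end{proof}

Note that $\short1$ is freely trivial. If $x\in\Sigma_R^{\pm1}$, then $\short x$ has bounded length, so $\delta_H(\short x,x)$ is bounded.

\section{Filling words}\label{sec:filling}

In this section, we prove Theorem~\ref{thm:main}. The next lemma reduces the filling problem to relations among shortcuts. We will apply it to $H$ for the upper bound and to $G$ for the lower bound.

\begin{lemma}\label{lem:collect}
Suppose that $J=H$ and $\Delta=\Lambda$, or that $J=G$ and $\Delta$ is a cocompact lattice in $L$. Let $\Sigma_\Delta$ be a finite generating set of $\widetilde\Delta$, which we include among the generators of $J$. There is a $C$ with the following property.

Suppose that each $u\in R$ with $|u|_G\le C\ell$ is assigned a word $\overline u$ representing it, with $\overline1$ freely trivial. Suppose that the words
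\begin{equation}\label{eq:relations}
\overline u\,x\,\overline{ux}^{\,-1}\quad(x\in\Sigma_R^{\pm1}),\qquad
\overline u\,s\,\overline{s^{-1}us}^{\,-1}s^{-1}\quad(s\in\Sigma_\Delta^{\pm1})
\end{equation}
have area at most $M$ in $J$ whenever they are defined. Then
$$\delta_J(\ell)\le C\bigl(\ell M+\delta_\Delta(C\ell)+\ell^2\bigr).$$
\end{lemma}

\begin{proof}
The subgroup $\pi^{-1}(\Delta)$ is cocompact in $J$ and is generated by $\Sigma_R\cup\Sigma_\Delta$. At cost $O(\ell)$, we can therefore replace a null word of length $\ell$ by a null word $w$ of length $O(\ell)$ in these letters.

Read $w$ from left to right. Using one relation \eqref{eq:relations} for each letter, convert each prefix to the form $w'\overline u$. Here $w'$ consists of the letters of $\Sigma_\Delta$ read so far, and $|u|_G=O(\ell)$. At the end, $w'$ represents an element of $Z$. By \eqref{eq:central}, we can convert it to a word $w''$ of length $O(\ell)$ in the generators of $Z$, at cost $O(\delta_\Delta(C\ell)+\ell^2)$. These generators lie in $\Sigma_R$. Thus $O(\ell)$ further relations convert the cyclic conjugate $\overline u\,w''$ to $\overline1$.
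\end{proof}

\begin{lemma}\label{lem:lower}
We have $\delta_\Lambda\lesssim\delta_H$ and $\delta_G(\ell)\lesssim\ell\,\delta_H(\ell)+\ell^3$.
\end{lemma}

\begin{proof}
By \eqref{eq:cocycle}, the maps $\tau$ and $\pi$ exhibit $\Lambda$ as a quasi-retract of $H$. This gives the first inequality.

For the second, let $\Delta$ be a cocompact lattice in $L$ \cite{Borel}, so that $\delta_\Delta(\ell)\lesssim\ell^2$. We apply Lemma~\ref{lem:collect} with $J=G$. For $u\ne1$, we take $\overline u$ to be the word from Lemma~\ref{lem:explicit}, using the same exponent $m=O(\ell)$ for all $u$. It suffices to convert a conjugate of each relation \eqref{eq:relations} to a word of length $O(\ell)$ in $\Sigma_H$, at cost $O(\ell^2)$ in $G$.

Each relation is a product of boundedly many syllables of length $O(\ell)$, and each syllable is a word in $R$ or a word in $\tL$. The endpoints of the syllables project into the set
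$$Y=\{\pi(sa_j^i)\mid s\in\Sigma_\Delta^{\pm1}\cup\{1\},\ 1\le j\le k,\ i\in\{0,m\}\},$$
whose cardinality is bounded. We claim that there is a $g\in L$ such that every point of $gY$ is within bounded distance of an element of $\Lambda$ of word length $O(m)$. We may prove this one factor at a time, so assume for the moment that $\Lambda$ is irreducible.

Suppose first that $L\ne\PSL(2,\R)$. Then $\Lambda$ is \emph{integrable}. This means that there is a fundamental domain $\cF'$ such that, if $\lambda(x,y)\in\Lambda$ is defined by $xy\in\lambda(x,y)\cF'$, then
$$I(y)=\int_{\cF'}|\lambda(x,y)|_\Lambda\,dx<\infty\qquad\text{for all }y\in L.$$
In rank at least $2$, this follows from Theorem~\ref{thm:known}(\ref{k:LMR}) and (\ref{k:tail}). In rank $1$, it is due to Shalom \cite{Shalom}; see also \cite{BFS}. The function $I$ is subadditive, so $I(y)=O(m)$ for $y\in Y$. Fix a bounded set $\cF''\subset\cF'$ of nearly full measure. By Markov's inequality and the invariance of $\vol$, some $g\in\cF'$ satisfies $gy\in\lambda(g,y)\cF''$ and $|\lambda(g,y)|_\Lambda=O(m)$ for all $y\in Y$.

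Now suppose that $L=\PSL(2,\R)$. Each sequence $\pi(sa_j^i)$, $i\ge0$, follows a geodesic ray in the hyperbolic plane. We choose coordinates in which the finitely many endpoints $\xi$ of these rays lie in $\R$. The set $D\subset\R$ of endpoints of rays that are bounded modulo $\Lambda$ is absolutely winning, and finite intersections of translates of such a set are nonempty \cite{McMullen}. So there is a translation $g$ with $g\xi\in D$ for every $\xi$. The sequences $g\pi(sa_j^i)$ then have bounded depth and bounded steps, and the claim follows.

By the claim, for each $y\in Y$ there is a bounded $b_y\in\tL$ such that $gy\,\pi(b_y)^{-1}$ is an element of $\Lambda$ of word length $O(\ell)$. If a syllable $w$ runs from a point over $y$ to a point over $y'$, replace it by $b_ywb_{y'}^{-1}$. This only conjugates the relation.

If $w$ is a word in $R$, then $y=y'$. Conjugating letter by letter converts $b_ywb_y^{-1}$ to a word of length $O(\ell)$ in $\Sigma_R$, at cost $O(\ell)$. If $w$ is a word in $\tL$, then $b_ywb_{y'}^{-1}$ lies in $\tLam$. It has length $O(\ell)$ in $\tL$, and its image has length $O(\ell)$ in $\Lambda$. Since $Z$ is undistorted, it has length $O(\ell)$ in $\tLam$. By \eqref{eq:central}, we can convert it to a word of that length in $\Sigma_\Lambda$ at cost $O(\ell^2)$.
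\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\delta_G$ is exponential, or if some $\Lambda_i$ has rank $2$, then $\delta_H$ is at least exponential by Lemma~\ref{lem:lower} and Theorem~\ref{thm:known}(\ref{k:dehn}). It is at most exponential by Lemma~\ref{lem:crude}.

Otherwise, $\delta_G$ and $\delta_\Lambda$ are polynomially bounded, by Theorems~\ref{thm:CT} and~\ref{thm:known}. Lemma~\ref{lem:template} provides an admissible pair $(\alpha,\beta)$. The shortcuts of Lemma~\ref{lem:shortcuts} then satisfy the hypotheses of Lemma~\ref{lem:collect} with $J=H$ and $M=O(\ell^\alpha)$. Thus $\delta_H(\ell)\lesssim\ell^{\alpha+1}+\delta_\Lambda(\ell)$.
\end{proof}

\section{Matching the exponents}\label{sec:sharp}

We now assume that every $\Lambda_i$ has rank at least $3$. Then $\tLam$ is undistorted in $\tL$ and has quadratic Dehn function. The argument of the last section loses a factor of $\ell$, because it moves a shortcut past one letter at a time. To avoid this loss, we will show that a shortcut can be moved past most long elements of $\Lambda$ in one step, and that every element is a product of boundedly many of these. We prove the second statement first.

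\begin{lemma}\label{lem:generate}
For each $i$, there are $k\ge1$ and $\eta>0$ with the following property. Let $n\ge1$ and $\cA\subset\Lambda_i$. Suppose that
$$\vol\{x\in\cF_i\mid xh\notin\cA\cF_i\}\le\eta$$
for every $h\in L_i$ with $|h|_L\le kn$. Then every $\lambda\in\Lambda_i$ with $|\lambda|_L\le n$ is a product of at most $k$ elements of $\Lambda_i$. Each of these either has length at most $k$ in $L$, or lies in $\cA^{\pm1}$ and has length at most $kn$ in $L$.
\end{lemma}

\begin{proof}
We drop the index $i$. We will use exponential mixing \cite[\S3]{KM}: there is an $L^2$-Sobolev norm $\|\cdot\|_l$, of some order $l$, such that smooth functions $\varphi,\psi$ on $\Lambda\backslash L$ satisfy
\begin{equation}\label{eq:mixing}
\Bigl|\int\varphi(x)\psi(xb)\,dx-\int\varphi\int\psi\Bigr|\le Ce^{-c|b|_L}\|\varphi\|_l\|\psi\|_l
\end{equation}
for all $b\in L$.

Given $\eta$, choose $D$ with $\vol\{d>D\}\le\eta$. For $|h|_L\le kn$, let $E_h\subset\Lambda\backslash L$ be the set represented by those $x\in\cF$ for which $d(x)>D$, or $d(xh)>D$, or $xh\notin\cA\cF$. Then $\vol(E_h)\le3\eta$. Call a pair of points of $L$ a \emph{step} if it is within bounded distance of a pair $(x,xh)$ with $\Lambda x\notin E_h$. The two points of a step are within $D+O(1)$ of elements $\lambda_1,\lambda_2\in\Lambda$ with $\lambda_1^{-1}\lambda_2\in\cA$. It is therefore enough to join a point near $1$ to a point near $\lambda$ by boundedly many steps or reversed steps, each of length $O(n)$.

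Let $\lambda=k_1ak_2$ be a Cartan decomposition, with $a$ in the closed positive chamber $A^+$ of a maximal split torus $A$. Let $P$ be the corresponding minimal parabolic subgroup, and let $N^-$ be the opposite unipotent subgroup. For $b\in A^+$, the maps $p\mapsto b^{-1}pb$ on $P$ and $\nu\mapsto b\nu b^{-1}$ on $N^-$ send bounded sets to bounded sets, uniformly in $b$. Choose $p,p'\in P$ and $\nu\in N^-$ independently, with fixed smooth compactly supported densities, and put
$$x=k_1\,p\,(a\nu a^{-1}).$$
Then $x$ is within bounded distance of $1$, and $xa=k_1a(a^{-1}pa)\nu$ is within bounded distance of $\lambda$. The product map $P\times N^-\to L$ is an open embedding, so $\Lambda x$ has a smooth density $\varphi$ with $\|\varphi\|_l\le e^{Cn}$.

Let $t=C_1n$, where $C_1$ is large, and choose $b\in A^+$ with $\|\log b\|=t$. Let $0<\theta<1$. Since $\dim A\ge2$, there are
$$b^{-1}=b_0,\ b_1,\ \dots,\ b_M=ab\quad\text{in }A$$
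with $M\le C/\theta$, with $t\le\|\log b_j\|\le2t$, and with $\|\log(b_j^{-1}b_{j+1})\|\le\theta t$. Our chain of points is $x,xb_0,\dots,xb_M,xa$.

We first treat its two ends. Let $x_1=k_1p\nu$. Then $x^{-1}x_1$ is a bounded element of $N^-$, so $(x,xb^{-1})$ is within bounded distance of $(x_1,x_1b^{-1})$. Let $x_2=xap'$. Then $(xa,xab)$ is within bounded distance of $(x_2,x_2b)$. The products $p\nu$ and $\nu p'$ have bounded densities in $L$. Hence $\Lambda x_1$ has bounded density, and so does $\Lambda x_2$, as we see by conditioning on $p$. Thus $(x,xb_0)$ and $(xa,xb_M)$ are both steps except with probability $C\eta$, where $C$ does not depend on $C_1$, $\theta$, or $\eta$.

Next let $h=b_j^{-1}b_{j+1}$. There is a radius $r\ge ce^{-C\theta t}$ such that $|y|_L\le r$ implies $|y|_L\le1$ and $|h^{-1}yh|_L\le1$. Choose $y$ independently, with a smooth bump density on the ball of radius $r$. Let $\psi(x')$ be the probability that $x'y\in E_h$. Then $\int\psi\le3\eta$, and differentiating the bump function shows that $\|\psi\|_l\le Cr^{-l}$. By \eqref{eq:mixing}, the probability that $\Lambda xb_jy\in E_h$ is at most
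$$3\eta+C\exp(Cn+C\theta t-ct).$$
Outside this event, $(xb_j,xb_{j+1})$ is a step.

We choose the constants in the following order. Take $\theta$ so that $C\theta\le c/2$; this bounds $M$. Take $\eta$ so that $(C+4M)\eta<1$. Take $C_1$ so that the exponential term is at most $\eta$ for all $n\ge1$. Finally, take $k$ large compared with $C_1$, $M$, and $D$. With positive probability, all the pairs considered are then steps.
\end{proof}

Suppose now that $\delta_G(\ell)\lesssim\ell^\alpha$, where $\alpha\ge2$. By Theorem~\ref{thm:main} and Lemma~\ref{lem:template}(2), the pair $(\alpha,1)$ is admissible. We use the shortcuts constructed from this pair, which have length $O(|u|_G+1)$. For $\lambda\in\tLam$, let $w_\lambda$ be a shortest word for $\lambda$ in $\Sigma_\Lambda$, and put
$$\kappa_n(\lambda)=\sup_{u\in R,\ |u|_G\le n}\delta_H\bigl(\short u\,w_\lambda,\ w_\lambda\,\short{\lambda^{-1}u\lambda}\bigr).$$
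For each fixed $\lambda$, Lemma~\ref{lem:shortcuts}(\ref{s:conj}) gives $\kappa_n(\lambda)=O(n^\alpha)$. Suppose that $\lambda=\lambda_1^{\pm1}\cdots\lambda_k^{\pm1}$, where each $\lambda_j$ has word length at most $kn$. We can convert $w_\lambda$ to $\prod w_{\lambda_j}^{\pm1}$ at quadratic cost and move the shortcut past one factor at a time. This gives
\begin{equation}\label{eq:subadd}
\kappa_n(\lambda)\le\sum_j\kappa_{Kn}(\lambda_j)+Kn^2,
\end{equation}
where $K$ depends only on $k$.

\begin{lemma}\label{lem:mostconj}
For all $K\ge1$ and $\eta>0$, there is a $C$ with the following property. Let $n\ge1$ and let $h\in L$ satisfy $|h|_L\le Kn$. For all $x\in\cF$ outside a set of measure $\eta$, the element $\lambda\in\Lambda$ defined by $xh\in\lambda\cF$ satisfies $\kappa_{Kn}(\tau(\lambda))\le Cn^\alpha$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $K$ and $\eta$. We lift to $\tL$. Let $x\in\tF$ be random, and write
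$$x'=x\tau(h)=\lambda f,\qquad\lambda\in\tLam,\ f\in\tF.$$
Then $f$ is also distributed according to $\vol$. By \eqref{eq:cocycle}, $\lambda$ differs from $\tau(\pi(\lambda))$ by one of finitely many elements. By \eqref{eq:subadd}, after increasing $K$, it suffices to bound $\kappa_{Kn}(\lambda)$.

Choose a bounded set $\Omega_1\subset\tF$ of measure at least $1-\eta/10$. Choose an integer $n_1=O(n)$ so large that, whenever $x,f\in\Omega_1$ and $|u|_G\le Kn$, it exceeds
$$n(u),\qquad n(\lambda^{-1}u\lambda),\qquad|x^{-1}ux|_G,\qquad|x'^{-1}ux'|_G.$$
We use $\mu_{n_1}$ for both measures in the definition of $p_C$. Call $y\in\Omega_1$ \emph{typical} if the average of $p_C(y,y')$ over $y'\in\Omega$ is at most $\epsilon$. We claim that, when $C$ is large, the following hold outside a set of measure $\eta$:
\begin{enumerate}
\item[(a)] $x$ and $f$ lie in $\Omega_1$ and are typical;
\item[(b)] $p_C(x,x')\le\epsilon$;
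\item[(c)] $\delta_H(\langle x,x'\rangle,w_\lambda)\le Cn^\alpha$.
\end{enumerate}

Parts (a) and (b) follow from Lemma~\ref{lem:usually} and Markov's inequality. For (c), let $w$ be a word of length $O(n)$ in $\Sigma_L$ representing $\tau(h)$ in $\tL$. By admissibility, we can convert $\langle x,x'\rangle$ to $T(x,w)$ at cost $O(n^\alpha)$ outside a set of small measure. The word $T(x,w)$ is a product of $O(n)$ words $\omega(\lambda_j)^{\pm1}$, where $\lambda_j\in\tLam$ and $\prod\lambda_j^{\pm1}=\lambda$. If $d_j$ is the depth of the corresponding vertex, then $\omega(\lambda_j)$ and $w_{\lambda_j}$ have length $O(1+d_j)$. Since $\delta_H$ is polynomially bounded, replacing every $\omega(\lambda_j)$ by $w_{\lambda_j}$ has expected cost $O(n)$, and the resulting word has expected length $O(n)$. Markov's inequality and the quadratic Dehn function of $\tLam$ now give (c).

Fix an $x$ satisfying (a)--(c), and let $u\in R$ be any element with $|u|_G\le Kn$. For $y'\in\Omega$, the word $\langle x,y'\rangle$ is null and has bounded length. Since $x$ is typical, Lemma~\ref{lem:compare} and Lemma~\ref{lem:shortcuts}(\ref{s:typical}) let us convert $\short u$ to $\sigma(x,v;u)$ at cost $O(n^\alpha)$, except with probability $13\epsilon$. In the same way, we can convert $\short{\lambda^{-1}u\lambda}$ to
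$$\sigma(f,v';\lambda^{-1}u\lambda)=\sigma(x',v';u),$$
except with probability $13\epsilon$. By (b), the conclusion of Lemma~\ref{lem:compare} holds for $x$ and $x'$ except with probability $4\epsilon$. Since $30\epsilon<1$, some $v$ and $v'$ allow all three conversions. Thus
$$\delta_H\bigl(\short u\,\langle x,x'\rangle,\ \langle x,x'\rangle\,\short{\lambda^{-1}u\lambda}\bigr)=O(n^\alpha),$$
and (c) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Suppose that $\delta_G(\ell)\lesssim\ell^\alpha$. Fix a factor $\Lambda_i$, and let $k$ and $\eta$ be as in Lemma~\ref{lem:generate}. Choose $K$ large in terms of $k$, and let $C$ be given by Lemma~\ref{lem:mostconj}. Then the set
$$\cA=\{\lambda\in\Lambda_i\mid\kappa_{Kn}(\tau(\lambda))\le Cn^\alpha\}$$
satisfies the hypothesis of Lemma~\ref{lem:generate}. By \eqref{eq:cocycle}, the factorizations given by that lemma lift to $\tLam$ with one extra bounded factor. We apply \eqref{eq:subadd}, first within each $\Lambda_i$ and then to the product of the $\Lambda_i$. This gives
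\begin{equation}\label{eq:allconj}
\kappa_n(\tau(\lambda))=O(n^\alpha)\qquad\text{for all $\lambda\in\Lambda$ with $|\lambda|_L\le n$.}
\end{equation}

For $h\in H$, write $h=\lambda u$ with $\lambda=\tau(\pi(h))$ and $u\in R$. Define the normal form $\nu(h)=w_\lambda\short u$, which has length $O(|h|_H+1)$. Suppose that $h=\lambda u$ and $h'=\lambda'u'$ have length at most $n$. Write $\lambda\lambda'=\lambda''z$, where $\lambda''=\tau(\pi(hh'))$ and $z\in Z$ is bounded. We convert $\nu(h)\nu(h')$ through the stages
\begin{align*}
w_\lambda\,\short u\,w_{\lambda'}\,\short{u'}
&\to w_\lambda w_{\lambda'}\,\short{\lambda'^{-1}u\lambda'}\,\short{u'}&&\text{by \eqref{eq:allconj}}\\
&\to w_{\lambda''}\,\short z\,\short{\lambda'^{-1}u\lambda'}\,\short{u'}&&\text{by \eqref{eq:central}}\\
&\to\nu(hh')&&\text{by Lemma~\ref{lem:shortcuts}(\ref{s:mult}).}
\end{align*}
The total cost is $O(n^\alpha)$.

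We finish with Gromov's dyadic subdivision \cite{Gromov}. Given a null word of length $\ell$, replace each letter by its normal form, and repeatedly merge adjacent normal forms in pairs. Round $j$ involves $O(\ell/2^j)$ merges, each of cost $O(2^{j\alpha})$. Summing over $j\le\lceil\log_2\ell\rceil$ gives $\delta_H(\ell)=O(\ell^\alpha)$.

Conversely, suppose that $\delta_H(\ell)\lesssim\ell^\alpha$. Then $\delta_G$ is polynomially bounded by Lemma~\ref{lem:lower}. Let $w$ be a null word of length $\ell$ in $\Sigma_G$, with prefixes $p_j$. Joining each $xp_j$ to $\rho(xp_j)$ by a shortest path in $G$ shows that
$$\delta_G(w)\le C\delta_H(T(x,w))+\sum_j\delta_G\bigl(C(1+d(xp_j))\bigr).$$
Both this sum and the length of $T(x,w)$ have expectation $O(\ell)$. Choosing $x$ so that both are $O(\ell)$ gives $\delta_G(w)=O(\ell^\alpha)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
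Up to finite index, each of these groups is a lattice in a Lie group $\cG=V\rtimes\prod\SL(d_j,\R)$, where $V$ is unipotent and every $d_j\ge4$. Its nonuniform factors have rank $d_j-1\ge3$. The upper triangular matrices with positive diagonal form a cocompact subgroup $N\rtimes A$ of $\cG$. The Lie algebra of $A$ consists of the diagonal matrices with trace zero on each block.

The weights on the Lie algebra of $N$ are the functions $t_i-t_j$ for $i<j$, together with the $t_i$ in the case of $\Z^p\rtimes\SL(p,\Z)$. Since the blocks have size greater than $2$, no weight is zero and no two are negatively proportional. By Theorems~\ref{thm:CT} and~\ref{thm:sharp}, the Dehn function of the lattice is at most quadratic. The lattice contains $\Z^2$, so it is not hyperbolic, and its Dehn function is also at least quadratic.
\end{proof}

\end{document}
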